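\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\bG}{\mathbb G}
\newcommand{\bV}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

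\title[Companions and finite \'etale monodromy]{Potentially Crystalline Local Systems on Projective Varieties: Companions and Finite \'Etale Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension over a finite extension of $\Q_p$. Suppose that a $\Z_p$-local system on $X$ becomes pointwise crystalline on a Galois alteration with an equivariant semistable model that has no triple points, for instance a smooth model. We prove that it becomes pointwise crystalline on a finite \'etale covering of $X$. This establishes the conjecture of Liu and Zhu for such local systems, with no restriction on the rank, the Hodge--Tate weights or the Newton polygons. The covering is a level structure on a mod $\ell$ companion. For smooth models we also construct $\ell$-adic companions. The conjecture for arbitrary de Rham local systems on projective varieties is not settled here.
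\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $\ell\neq p$, the potential semistability of an $\ell$-adic local system on a variety over a $p$-adic field is achieved by a level structure. Once the reduction modulo $\ell^2$ is trivialized, inertia acts unipotently on every fiber. A single finite \'etale covering thus treats all points at once.

For a de Rham $p$-adic local system, every fiber is potentially semistable by Berger's theorem \cite{Ber}. The obstruction to semistability is now the action of inertia on $D_{\mathrm{pst}}$, and this action does not come with a covering of the base that detects it. Liu and Zhu predicted that there is one.

\begin{conj}[{\cite[Rem.~1.4]{LZ}}, projective case]\label{conj:LZ}
Let $\bL$ be a de Rham $\Z_p$-local system on a smooth projective variety $X$ over a finite extension $K$ of $\Q_p$. There is a finite \'etale covering $X'\to X$ such that $\bL$ is semistable at all classical points of $X'$.
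\end{conj}

Shimizu proved this when $\bL$ has a single Hodge--Tate weight \cite{Sh1}, and he proved the local statement around classical points \cite{Sh2}. Du \cite{Du1} constructed a de Jong covering, in general infinite, when the Newton polygon function is constant. He later proved the local statement around every point of the adic space \cite[Thm.~1.4]{Du2}. For projective curves, Diao, Moon and Yao obtained a finite covering that may be ramified \cite[Thm.~1]{DMY}; see also \cite[Rem.~1.3]{Du2}. The global coverings in these works are infinite or ramified, so the remaining problem is to replace them by finite \'etale ones. We do this for a class of ramified coverings in every dimension.

\begin{defn}\label{defn:model}
Let $X$ be a smooth, projective, geometrically connected variety over $K$. A \emph{Galois model} of $X$ consists of
\begin{enumerate}
\item a finite extension $K'/K$ and a projective strictly semistable $\cO_{K'}$-scheme $\cY$, with generic fiber $Y$;
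\item an action of a finite group $G$ on $\cY$ by $\cO_{K'}$-automorphisms;
\item a $G$-invariant $K'$-morphism $f\colon Y\to X_{K'}$ such that $Y/G\to X_{K'}$ is birational.
\end{enumerate}
The model has \emph{no triple points} if each point of its special fiber lies on at most two irreducible components. A $\Z_p$-local system $\bL$ on $X$ is \emph{crystalline on the model} if $f^*\bL$ is crystalline at all classical points of $Y$.
\end{defn}

The map $f$ may be ramified and need not be finite, and $p$ may divide $|G|$. Our main theorem reads as follows.

\begin{thm}[\S\ref{ss:end}]\label{thm:main}
Fix a Galois model of $X$ with no triple points. There is a finite \'etale covering $X'\to X$ such that every $\Z_p$-local system on $X$ that is crystalline on the model is crystalline at all classical points of $X'$. In particular, Conjecture~\ref{conj:LZ} holds for these local systems.
\end{thm}

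One covering serves local systems of all ranks. We obtain it by constructing local systems with coefficients prime to $p$ that see the inertia action on $D_{\mathrm{pst}}$. Fix isomorphisms $\iota_\ell\colon\ol\Q_p\cong\ol\Q_\ell$ for the primes $\ell\ne p$, and write $\WD(V)$ for the Weil--Deligne representation of a de Rham representation $V$.

\begin{thm}[\S\ref{ss:companionsX}]\label{thm:companion}
Let $\bL$ be crystalline on a Galois model with no triple points.
\begin{enumerate}
\item For almost all $\ell$, there are a finite extension $K''/K'$ and an $\ol\F_\ell$-local system $\bG$ on $X_{K''}$, of the same rank as $\bL$, with the following property. For every finite extension $F/K''$ and every $x\in X(F)$, the inertia group $I_F$ has the same kernel on $\bG_x$ and on $\WD(\bL_x)$. Hence $\bL_x$ is crystalline if and only if $\bG_x$ is unramified.
\item Suppose that $\cY$ is smooth. There is a finite extension $K''/K'$ and, for every $\ell\neq p$, a lisse Weil $\ol\Q_\ell$-sheaf $\bV$ on $X_{K''}$ with the following property. For all $F$ and $x$ as above, $I_F$ has finite image on $\bV_x$, and
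\[
\tr(\gamma\mid\bV_x)=\iota_\ell\tr(\gamma\mid\WD(\bL_x))\qquad\text{for all }\gamma\in W_F .
\]
\end{enumerate}
\end{thm}

For the $p$-adic Tate module of an abelian scheme, $\bG$ plays the role of the $\ell$-torsion. Theorem~\ref{thm:companion} provides such an object without assuming that $\bL$ comes from geometry.

\begin{rem}
\begin{enumerate}
\item An extension of the base field does not suffice in Theorem~\ref{thm:main}, even for smooth models. The first counterexample to such a statement is due to Lawrence and Li \cite{LL}. The variant in \cite[Rem.~5.11]{DY} is $[p]_*\Z_p$ on an elliptic curve with good ordinary reduction, and it has the smooth Galois model given by $[p]$.
\item On a curve the condition on triple points is empty. By \cite[Thm.~1]{DMY} and semistable reduction for a Galois closure, our hypothesis then holds for every $\bL$ with potentially crystalline fibers. In higher dimension it is a real restriction.
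\item We fall short of Conjecture~\ref{conj:LZ} in two ways: we exclude triple points, and we exclude nonzero monodromy operators. Remark~\ref{rem:limits} explains where each assumption is used.
\end{enumerate}
\end{rem}

\medskip\noindent
\textbf{The idea of the proof.} The local system $f^*\bL$ gives $G$-equivariant $F$-isocrystals on the strata of the special fiber of $\cY$. The inertia action on $\WD(\bL_x)$ factors through the action of a stabilizer in $G$ on a fiber of one of them. The residue field is finite, so these $F$-isocrystals have $\ell$-adic companions. Frobenius traces determine the characters of the stabilizers, and the companions therefore carry the same stabilizer actions.

Along the double locus, the companions are only known to agree up to semisimplification. For large $\ell$, purity forces their reductions to be geometrically semisimple, and then the reductions glue. The glued sheaf lifts to $\cY$. Stabilizers of points in characteristic zero act trivially on it, because they act trivially on $f^*\bL$. So it descends to an unramified sheaf on $X$.

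The main inputs are the pointwise criterion of Guo--Yang \cite{GY} and the companion theorems of Abe--Esnault \cite{AE} and Kedlaya \cite{Ked1}. Companions in the presence of stabilizers were studied by Zheng \cite{Zh} for \'etale coefficients. The semisimplicity of reductions is due to Cadoret--Hui--Tamagawa \cite{CHT} for sheaves coming from smooth proper families and to Cadoret \cite{Cad} in general; we include a proof of the case we need.

\medskip\noindent
\textbf{Outline.} In \S\ref{s:types} we compute the Weil--Deligne representations of the fibers of $\bL$ on the special fiber of a model. In \S\ref{s:comp} we construct equivariant companions and glue their reductions. In \S\ref{s:proof} we descend them to $X$ and prove the theorems.

\medskip\noindent
\textbf{Notation and conventions.} The field $K$ is finite over $\Q_p$, with uniformizer $\varpi$ and residue field $k=\F_q$, where $q=p^a$. We take $\ol K=\ol\Q_p$. The Weil group $W_k$ is generated by the geometric Frobenius, and $\deg\colon W_k\to\Z$ sends this generator to $1$. For $F/K$ finite, $I_F\subset W_F\subset W_K$ are the inertia and Weil groups. For $x\in X(F)$, the symbol $\bL_x$ denotes the stalk with $p$ inverted, as a representation of $\Gal(\ol K/F)$.

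An element $\gamma\in W_F$ acts on $\WD(V)=D_{\mathrm{pst}}(V)\otimes_{\Q_p^{\mathrm{nr}}}\ol\Q_p$ through the linear operator $\gamma\varphi^{a\deg\gamma}$, cf.\ \cite{Fo}. A potentially crystalline $V$ is crystalline if and only if $I_F$ acts trivially on $\WD(V)$. For a nonzero scalar $c$, we write $c^{\deg}$ for the unramified character sending the geometric Frobenius to $c$.

\section{Inertia actions on a semistable model}\label{s:types}

From now on we fix a Galois model with no triple points and replace $K$ by $K'$. Let $\bL$ be crystalline on the model. Write $Y_0$ for the special fiber, $\wt Y$ for its normalization, $D$ for its reduced singular locus, and $\wt D\subset\wt Y$ for the preimage of $D$. The schemes $\wt Y$, $D$ and $\wt D$ are smooth and projective over $k$, and $G$ acts on them.

\subsection{Fibers of equivariant objects}

Let $T$ be a smooth projective $k$-scheme with a $G$-action. The group $W_k\times G$ acts on $T(\ol k)$. We write $W_t$ for the stabilizer of a point $t$, and $G_t=W_t\cap G$. The group $W_t$ acts on the stalk at $t$ of any $G$-equivariant lisse Weil sheaf.

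Now let $\cE$ be a $G$-equivariant convergent $F$-isocrystal on $T$. Its fiber at $t$ is a $\varphi$-module over $\Q_p^{\mathrm{nr}}$, with a semilinear action of $W_t$ commuting with $\varphi$. Let $\cE_t$ be the extension of scalars of this fiber to $\ol\Q_p$, where $w\in W_t$ acts through the linear operator $w\varphi^{a\deg w}$. When $G$ is trivial, this is the usual Frobenius action.

For $y\in Y(\ol K)$, let $W_y\subset W_K\times G$ and $G_y\subset G$ be the stabilizers. If $y$ specializes to $t\in Y_0(\ol k)$, there is a reduction map $W_y\to W_t$, where $W_t$ is defined as above. If $(\gamma,g)\in W_y$, then $\gamma$ fixes $f(y)$. Thus $W_y$ acts on $\WD(\bL_{f(y)})$ through the first projection.

\subsection{The $F$-isocrystals on the strata}

We use the following result of \cite[Thm.~1.1]{GY} and \cite[Prop.~3.36 and Cor.~5.2]{DLMS}; see also \cite[\S2.2]{Du1}.

\begin{thm}\label{thm:GY}
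Let $\bM$ be a $\Z_p$-local system on the generic fiber of a semistable formal $\cO_K$-scheme, semistable at all classical points. Then $\bM$ is associated with a finite locally free $F$-isocrystal on the absolute log crystalline site of the special fiber. This $F$-isocrystal is functorial in $\bM$ and compatible with pullback. Over the ring of integers of a finite extension of $K$, it recovers the $(\varphi,N)$-module $D_{\mathrm{st}}$.
\end{thm}

The next proposition removes the log structure. The relation between residues and monodromy operators in its proof is also central in \cite{DY}.

\begin{prop}\label{prop:strata}
There are $G$-equivariant convergent $F$-isocrystals $\cE_{\wt Y}$ on $\wt Y$ and $\cE_D$ on $D$ with the following properties.
\begin{enumerate}
\item Their pullbacks to $\wt D$ are equivariantly isomorphic.
\item For $t\in Y_0(\ol k)$, put $\cE_t=\cE_{D,t}$ if $t\in D$, and $\cE_t=\cE_{\wt Y,t}$ otherwise. If $y\in Y(\ol K)$ specializes to $t$, there is a $W_y$-equivariant isomorphism
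\[
\WD(\bL_{f(y)})\cong\cE_t .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cE^{\log}$ be the log $F$-isocrystal on $Y_0$ associated with $f^*\bL$. It is $G$-equivariant by functoriality. Let $T$ be a connected component of $\wt Y$ or of $D$.

Locally on $\cY$, choose \'etale coordinates $u_1,\dots,u_r,v_1,v_2,\dots$ with $u_1\cdots u_r=\varpi$. Then $T$ is cut out by the $u_i$ with $i$ in some set $J$. Lift $T$ locally to a smooth affine formal $W(k)$-scheme $\widehat T$ with coordinates $u_i$ ($i\notin J$) and $v_j$. Put $u_i=0$ on $\widehat T$ for $i\in J$. We give $\widehat T$ the log structure with chart $u_1,\dots,u_r$, and the Frobenius lift that raises the coordinates to the $p$-th power.

The value of $\cE^{\log}$ on $\widehat T$ is a finite projective $\cO(\widehat T)[1/p]$-module $E$. It carries a Frobenius structure and commuting operators
\[
\nabla_i=\nabla(u_i\partial/\partial u_i),\qquad \nabla(\partial/\partial v_j).
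\]
Let $N_i$ be the linear operator induced by $\nabla_i$ on $E/u_iE$. For $i\in J$, we have $N_i=\nabla_i$.

We claim that all $N_i$ vanish. Let $z$ be a closed point of $T$. When $u_i(z)=0$, let $N_i(z)$ be the value of $N_i$ at the Teichm\"uller lift of $z$. Take a classical point $y$ specializing to $z$, and let $e_i$ be the valuation of $u_i(y)$. Pull $\cE^{\log}$ back along $y$. By Theorem~\ref{thm:GY}, the monodromy operator on $D_{\mathrm{st}}((f^*\bL)_y)$ is a nonzero scalar multiple of
\[
\sum_{u_i(z)=0}e_iN_i(z).
\]
This sum is zero because the fiber at $y$ is crystalline. At a smooth point there is one term. At a double point, every positive rational ratio $e_1/e_2$ occurs for some $y$. In both cases each $N_i(z)$ is zero. A nonzero function on a smooth formal $W(k)$-scheme can be scaled to be nonzero modulo $p$, so it cannot vanish at lifts of all closed points. The claim follows.

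Hence $\nabla$ is an integrable connection on $E$ without poles. With its Frobenius structure, it defines a convergent $F$-isocrystal on the chosen open subset of $T$, cf.\ \cite[\S2]{Ked2}.

The transition maps of $\cE^{\log}$ between two lifts of a morphism are given by the logarithmic Taylor series. This series involves the operators
\[
\nabla_i(\nabla_i-1)\cdots(\nabla_i-n+1).
\]
For $n\geq1$, such an operator is zero if $i\in J$, and equals $u_i^n\nabla(\partial/\partial u_i)^n$ if $i\notin J$. So the logarithmic Taylor series is the ordinary one, and it does not depend on how the log structures are lifted. The local $F$-isocrystals therefore glue, and they inherit the $G$-action. Their restrictions to smaller strata and to closed points are again the values of $\cE^{\log}$. This gives $\cE_{\wt Y}$ and $\cE_D$, and proves (1).

For $y\in Y(\ol K)$, pullback along $y$ now gives a $\varphi$-equivariant isomorphism $c_y$ from $D_{\mathrm{pst}}(\bL_{f(y)})$ to the fiber at the specialization of $y$. It involves no choice of uniformizer, since the monodromy operator vanishes. Functoriality gives $c_{\gamma y}\circ\gamma=\gamma\circ c_y$ for $\gamma\in W_K$, and $c_{gy}=g\circ c_y$ for $g\in G$. Thus $c_y$ commutes with the semilinear actions of $W_y$, and hence with the linearized actions.
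\end{proof}

For $t\in Y_0(\ol k)$, define
\[
H_t(\bL)=\ker\bigl(G_t\to\mathrm{GL}(\cE_t)\bigr).
\]

\begin{cor}\label{cor:criterion}
\begin{enumerate}
\item If $y\in Y(\ol K)$ specializes to $t$, then $G_y\subset H_t(\bL)$.
\item Let $F/K$ be finite and $x\in X(F)$. There is a point $y\in Y(\ol K)$ above $x$, independent of $\bL$, such that every $\gamma\in W_F$ lifts to an element $(\gamma,g_\gamma)\in W_y$.
\item Let $t$ be the specialization of this $y$. An element $\gamma\in I_F$ acts trivially on $\WD(\bL_x)$ if and only if $g_\gamma\in H_t(\bL)$.
\end{enumerate}
\end{cor}

\begin{proof}
The subgroup $G_y\subset W_y$ acts trivially on $\WD(\bL_{f(y)})$, so (1) follows from Proposition~\ref{prop:strata}(2).

For (2), a regular system of parameters at $x$ defines a valuation of the function field of $X_F$ with center $x$ and residue field $F$. The map $(Y/G)_F\to X_F$ is proper and birational. The center of this valuation on $(Y/G)_F$ is therefore an $F$-point above $x$. It corresponds to a Galois-stable $G$-orbit in $Y(\ol K)$, and we take $y$ in this orbit.

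For $\gamma\in I_F$, the element $(\gamma,g_\gamma)$ reduces to $g_\gamma\in G_t$. Proposition~\ref{prop:strata}(2) then gives (3).
\end{proof}

\section{Companions on the special fiber}\label{s:comp}

The goal of this section is to construct an equivariant local system with finite coefficients on $Y_0$, on whose stalk at $t$ the group $G_t$ acts with kernel $H_t(\bL)$.

\subsection{Compatible systems}

Let $Z$ be a smooth projective $k$-scheme. A \emph{compatible system of weight $0$} on $Z$ is a family $A=(A_\ell)_{\ell\ne p}$ of lisse $\ol\Q_\ell$-sheaves with the following property. For every $n$ and every $z\in Z(\F_{q^n})$, the polynomial
\[
\iota_\ell^{-1}\det(1-u\,\Frob_z\mid A_\ell)
\]
is independent of $\ell$, and its roots are algebraic numbers all of whose complex conjugates have absolute value $1$. The sheaves $A_\ell$ need not be semisimple. We write $\tr(\Frob_z\mid A)$ for the common trace.

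\begin{thm}\label{thm:known}
Assume that $Z$ is connected.
\begin{enumerate}
\item Let $\cE$ be a convergent $F$-isocrystal on $Z$. There are compatible systems $A^1,\dots,A^m$ of weight $0$ and scalars $c_j\in\ol\Q_p^\times$ such that
\[
\tr(\Frob_z\mid\cE)=\sum_j c_j^n\tr(\Frob_z\mid A^j)\qquad\text{for all } n \text{ and } z\in Z(\F_{q^n}).
\]
\item The irreducible constituents of a compatible system of weight $0$ can be arranged into compatible systems of weight $0$. If one member of such a system is irreducible, then all are.
\item If the members of such a system are irreducible, then their reductions to $\ol\F_\ell$ are irreducible for almost all $\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $Z$ is proper, $\cE$ is overconvergent. After extending coefficients to $\ol\Q_p$, each irreducible constituent is a constant twist of an object with determinant of finite order. Such an object is pure of weight $0$ and has $\ell$-adic companions, by \cite{AE} and \cite{Ked1}, which rest on \cite{Abe} and \cite{Laf}. This is (1). Part (2) follows from \cite{Laf} and \cite{Dr}, after the same twisting. For (3), twist so that the determinant has finite order. The family then belongs to a system with coefficients in the completions of a number field \cite{Laf,Chin,Del2,Dr}, and the assertion is proved for these systems in \cite{BGP}.
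\end{proof}

\subsection{Equivariant companions}\label{ss:equiv}

After a finite unramified extension of $K$, there is a smooth complete intersection surface $S$ over $k$ on which $G$ acts freely \cite[\S20]{Se}. It is geometrically connected and geometrically simply connected. For a smooth projective $k$-scheme $T$ with a $G$-action, put
\[
Z_T=(T\times S)/G.
\]
This scheme is smooth and projective. By \cite[Exp.~X]{SGA1}, pullback identifies the finite \'etale coverings of $T$ with those of $T\times S$. So local systems on $Z_T$ are the same as $G$-equivariant local systems on $T$. This holds over $k$ and over $\ol k$, with finite or $\ell$-adic coefficients.

Let $\cE$ be an equivariant convergent $F$-isocrystal on $T$. Its pullback to $T\times S$ descends to $Z_T$. Apply Theorem~\ref{thm:known}(1) on each connected component of $Z_T$, and define
\begin{equation}\label{eq:El}
\cE_\ell=\bigoplus_j A^j_\ell\otimes\iota_\ell(c_j)^{\deg}.
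\end{equation}
We regard $\cE_\ell$ as an equivariant lisse Weil sheaf on $T$.

\begin{lem}\label{lem:traces}
For all $t\in T(\ol k)$ and all $w\in W_t$, we have
\[
\tr(w\mid\cE_{\ell,t})=\iota_\ell\tr(w\mid\cE_t).
\]
In particular, $G_t$ has the same kernel on $\cE_{\ell,t}$ and on $\cE_t$.
\end{lem}

\begin{proof}
First let $w$ have degree $n>0$. By the Lefschetz trace formula and the Weil bounds, $w$ has $q^{2n}+O(q^{3n/2})$ fixed points in $S(\ol k)$, with a constant depending only on $S$. So for large $n$ there is a fixed point $s$. The image $z$ of $(t,s)$ lies in $Z_T(\F_{q^n})$, and $w$ acts on both fibers as $\Frob_z$. The formula follows in this case.

For general $w$, choose $m>0$ such that $w_0=(\Frob^m,1)$ fixes $t$. Evaluated at $ww_0^j$, the two sides are sequences indexed by $j\in\Z$. By the Cayley--Hamilton theorem they satisfy a common linear recurrence with nonzero constant term. They agree for large $j$, and hence for $j=0$. The last assertion holds because the kernel of a representation of a finite group in characteristic zero is determined by its character.
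\end{proof}

\subsection{Semisimplicity of reductions}

The following is a special case of the results of \cite{Cad}, which extend \cite{CHT}.

\begin{prop}\label{prop:ss}
Let $A$ be a compatible system of weight $0$ on a smooth projective $k$-scheme $Z$. For almost all $\ell$, the reduction of every lisse lattice in $A_\ell$ is semisimple on $Z_{\ol k}$.
\end{prop}

\begin{proof}
We may extend $k$ and assume that $Z$ is geometrically connected of positive dimension. The geometric fundamental group of a smooth complete intersection curve surjects onto that of $Z$, so we may assume that $Z$ is a curve. After a further extension, Theorem~\ref{thm:known}(2) lets us assume that the constituents of $A$ are geometrically irreducible compatible systems. A bar over a sheaf will denote the reduction of a lattice.

Let $B$ be a constituent, of rank $r$. Apply Theorem~\ref{thm:known}(3) over the extension of $k$ of degree $r!$. Clifford theory then shows that $\ol B_\ell$ is geometrically irreducible for almost all $\ell$.

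Let $B'$ be a second constituent. Suppose that $\ol B_\ell$ and $\ol B'_\ell$ are geometrically isomorphic for infinitely many $\ell$. We show that $B$ and $B'$ are then geometrically isomorphic. By Schur's lemma, for almost all of these $\ell$ we have
\[
\ol B'_\ell\cong\ol B_\ell\otimes\ol c_\ell^{\,\deg}\qquad\text{with }\ol c_\ell\in\ol\F_\ell^\times .
\]
Compare determinants at a fixed closed point of degree $d$. We find that $\ol c_\ell^{\,rd}$ is the reduction of a fixed algebraic number $\delta$. So there is a root $c$ of $c^{rd}=\delta$ such that $\iota_\ell(c)$ reduces to $\ol c_\ell$ for infinitely many $\ell$. For each $z\in Z(\F_{q^n})$, the algebraic number
\[
\tr(\Frob_z\mid B')-c^n\tr(\Frob_z\mid B)
\]
has positive valuation at infinitely many primes, and is therefore zero. By Chebotarev's theorem, $B'\cong B\otimes c^{\deg}$.

Let $M_\ell$ be the $\Hom$ sheaf between lattices in $B_\ell$ and $B'_\ell$. We have shown that for almost all $\ell$,
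\[
\dim H^0(Z_{\ol k},\ol M_\ell)=\dim H^0(Z_{\ol k},M_\ell[1/\ell]).
\]
The same equality holds for $H^2$ by duality, and then for $H^1$ by the Euler characteristic. Hence the cohomology of $M_\ell$ is torsion free and commutes with reduction.

By \cite{Del1}, $H^i(Z_{\ol k},M_\ell[1/\ell])$ is pure of weight $i$. The characteristic polynomial of Frobenius on $H^1$ can thus be read from the $L$-function. It equals $\iota_\ell(P)$ for a polynomial $P$ with algebraic coefficients that is independent of $\ell$, and $P(1)\ne0$. We conclude that for almost all $\ell$ and all pairs $B,B'$,
\begin{equation}\label{eq:no1}
\text{$1$ is not a Frobenius eigenvalue on }H^1\bigl(Z_{\ol k},\Hom(\ol B_\ell,\ol B'_\ell)\bigr).
\end{equation}

The reduction of any lattice in $A_\ell$ has a filtration over $Z$ with graded pieces of the form $\ol B_\ell$. Consider one step $0\to R\to R'\to\ol B_\ell\to0$. Its geometric extension class is a Frobenius-invariant element of $H^1(Z_{\ol k},\Hom(\ol B_\ell,R))$. By \eqref{eq:no1} and d\'evissage on $R$, this class is zero. Induction on the length finishes the proof.
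\end{proof}

\subsection{Gluing along the double locus}

\begin{prop}\label{prop:glue}
For almost all $\ell$, after a finite extension of $k$, there is a $G$-equivariant $\ol\F_\ell$-local system $\cG$ on $Y_0$, of the same rank as $\bL$, such that
\[
\ker\bigl(G_t\to\mathrm{GL}(\cG_t)\bigr)=H_t(\bL)\qquad\text{for all }t\in Y_0(\ol k).
\]
\end{prop}

\begin{proof}
Assume $\ell\nmid p|G|$. For $T=\wt Y$ and $T=D$, form the companion \eqref{eq:El} of $\cE_T$. Over $\ol k$ the constant twists disappear. Choose a lisse lattice in each $A^j_\ell$, and let $\cG_T$ be the sum of their reductions on $T_{\ol k}$.

The kernel of $\mathrm{GL}_n(\ol\Z_\ell)\to\mathrm{GL}_n(\ol\F_\ell)$ has no nontrivial element of order prime to $\ell$. So Lemma~\ref{lem:traces} shows that $G_t$ has the same kernel on $\cG_{T,t}$ and on $\cE_{T,t}$.

By Proposition~\ref{prop:strata}(1), the pullbacks of the two companions to $Z_{\wt D}$ have the same Frobenius traces. They therefore have isomorphic semisimplifications. By the Brauer--Nesbitt theorem, the same is true of the pullbacks of $\cG_{\wt Y}$ and $\cG_D$ to $(Z_{\wt D})_{\ol k}$. Now apply Proposition~\ref{prop:ss} to the pullbacks to $Z_{\wt D}$ of the finitely many systems $A^j$. For almost all $\ell$, both reductions are semisimple on $(Z_{\wt D})_{\ol k}$, and hence isomorphic. In other words, there is a $G$-equivariant isomorphism
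\begin{equation}\label{eq:glue}
\cG_{\wt Y}|_{\wt D_{\ol k}}\cong\cG_D|_{\wt D_{\ol k}}.
\end{equation}

There are no triple points, so $Y_0$ is the pushout of $\wt Y\leftarrow\wt D\to D$. By descent along the finite surjection $\wt Y\to Y_0$ \cite[Exp.~IX]{SGA1}, a local system on $Y_0$ amounts to local systems on $\wt Y$ and $D$ with an isomorphism between their pullbacks to $\wt D$. Thus \eqref{eq:glue} defines an equivariant local system $\cG$ on $Y_{0,\ol k}$ with the required kernels. It is defined over a finite field of coefficients, so it descends with its $G$-action to a finite extension of $k$.
\end{proof}

\section{A finite \'etale monodromy theorem}\label{s:proof}

We now lift the companions to characteristic zero and descend them to $X$. We freely make the finite unramified extensions of $K$ required in \S\ref{s:comp}.

\subsection{Descent to $X$}

\begin{lem}\label{lem:descent}
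Let $\cG$ be a $G$-equivariant locally constant sheaf with finite stalks on $Y_0$. Assume that $G_y$ acts trivially on $\cG_t$ whenever $y\in Y(\ol K)$ specializes to $t$. Then there is a locally constant sheaf $\bG$ on $X$, functorial in $\cG$, with $W_y$-equivariant isomorphisms
\[
\bG_{f(y)}\cong\cG_t
\]
for all such $y$ and $t$. Here $W_y$ acts on $\bG_{f(y)}$ through the first projection.
\end{lem}

\begin{proof}
Since $\cY$ is proper over $\cO_K$, restriction to $Y_0$ is an equivalence on finite \'etale coverings \cite[Exp.~X]{SGA1}. So $\cG$ lifts uniquely to an equivariant finite \'etale $\cY$-scheme. Let $P\to Y$ be its generic fiber. A point $y$ extends to the strictly henselian ring $\cO_{\ol K}$, and this identifies $P_y$ with $\cG_t$ compatibly with $W_y\to W_t$. In particular, $G_y$ acts trivially on $P_y$.

It follows that every point $\wt y\in P_y$ has stabilizer $G_y$. The strict local rings of $P$ at $\wt y$ and of $Y$ at $y$ are $G_y$-equivariantly isomorphic. Their rings of invariants are the strict local rings of $P/G$ and $Y/G$. Hence $P/G\to Y/G$ is finite \'etale. Its pullback to $Y$ is $P$, as one checks on fibers.

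The proper birational map $Y/G\to X$ is an isomorphism over an open subset $U\subset X$ whose complement has codimension at least $2$. Since $X$ is smooth, Zariski--Nagata purity extends $(P/G)|_U$ uniquely to a finite \'etale $X$-scheme $\bG$. The variety $Y/G$ is normal, so the pullback of $\bG$ agrees with $P/G$ on all of $Y/G$. Thus $f^*\bG\cong P$ equivariantly, which gives the stated isomorphisms.
\end{proof}

The construction is compatible with products, so it preserves module structures. Applied to the finite quotients of a lattice, it also works for lisse $\ol\Q_\ell$-sheaves.

\subsection{Companions on $X$}\label{ss:companionsX}

\begin{proof}[Proof of Theorem~\ref{thm:companion}]
For (1), let $\cG$ be given by Proposition~\ref{prop:glue}. By Corollary~\ref{cor:criterion}(1), it satisfies the hypothesis of Lemma~\ref{lem:descent}. We obtain a local system $\bG$ on $X$.

Given $x\in X(F)$, choose $y$ and the elements $g_\gamma$ as in Corollary~\ref{cor:criterion}(2), and let $t$ be the specialization of $y$. By Lemma~\ref{lem:descent}, an element $\gamma\in I_F$ acts on $\bG_x$ as $g_\gamma$ acts on $\cG_t$. This action is trivial exactly when $g_\gamma\in H_t(\bL)$. By Corollary~\ref{cor:criterion}(3), this happens exactly when $\gamma$ acts trivially on $\WD(\bL_x)$. Finally, $\bL_x$ is potentially crystalline because $f$ is surjective. So it is crystalline if and only if $\bG_x$ is unramified.

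For (2), we have $Y_0=\wt Y$. Write the companion of $\cE_{\wt Y}$ as in \eqref{eq:El}. By Lemma~\ref{lem:traces} and Corollary~\ref{cor:criterion}(1), the group $G_y$ acts trivially on its stalk at $t$, and hence on the stalk of each summand $A^j_\ell$. Lemma~\ref{lem:descent} turns $A^j_\ell$ into a lisse sheaf $\bV^j$ on $X$. Put
\[
\bV=\bigoplus_j\bV^j\otimes\iota_\ell(c_j)^{\deg}.
\]
For $\gamma\in W_F$, let $w\in W_t$ be the reduction of $(\gamma,g_\gamma)$. Lemma~\ref{lem:descent}, Lemma~\ref{lem:traces} and Proposition~\ref{prop:strata}(2) give
\[
\tr(\gamma\mid\bV_x)=\iota_\ell\tr(w\mid\cE_t)=\iota_\ell\tr(\gamma\mid\WD(\bL_x)).
\]
The image of $I_F$ is contained in that of $G_t$, so it is finite.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First fix $\bL$, and let $\bG$ be as in Theorem~\ref{thm:companion}(1). Choose a finite \'etale covering $X_{\bL}\to X_{K''}$ that trivializes $\bG$. A classical point of $X_{\bL}$ with residue field $F$ gives a point $x\in X(F)$ at which $\bG_x$ is the trivial representation. So $\bL$ is crystalline at all classical points of $X_{\bL}$.

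It remains to make the covering independent of $\bL$. Let $g\in G$, and let $Y_0^g$ be its fixed locus. The element $g$ defines an automorphism of the restriction of $\cG$ to $Y_0^g$. Hence the set
\[
\{t\in Y_0^g(\ol k) : g\in H_t(\bL)\}
\]
is a union of geometric connected components of $Y_0^g$. It follows that the function $t\mapsto H_t(\bL)$ has only finitely many possibilities as $\bL$ varies.

By Corollary~\ref{cor:criterion}(3), two local systems with the same function are crystalline at the same points of $X(F)$, for every finite $F/K'$. Choose one local system $\bL_i$ for each function that occurs. The fiber product of the coverings $X_{\bL_i}$ over $X_{K'}$ has the required property.
\end{proof}

\begin{rem}\label{rem:limits}
\begin{enumerate}
\item The isomorphism \eqref{eq:glue} is obtained by comparing characters. At a triple point, three such isomorphisms would have to satisfy a cocycle condition. The $F$-isocrystals satisfy it, but we do not know how to transfer it to the companions.
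\item If the monodromy operators are nonzero, the companions on the open strata can ramify along the double locus. Gluing then involves extension classes, which are lost in the semisimplification \eqref{eq:El}.
\end{enumerate}
\end{rem}

\end{document}
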